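# One boundary patch determines Lipschitz coefficients in Maxwell's equations, including the magnetotelluric case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lipschitz permeability, permittivity and conductivity in a bounded Lipschitz domain of $\mathbb R^3$ are determined by measurements at one frequency, with inputs and observations on the same arbitrary open piece of the boundary. The permittivity may vanish, as it does in magnetotellurics. No geometric condition is imposed on the inaccessible boundary, and the coefficients need not be known anywhere.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected Lipschitz domain, let $\Gamma\subset\partial\Omega$ be nonempty and relatively open, and fix $\omega>0$. Consider
$$\operatorname{curl}E=i\omega\mu H,\qquad \operatorname{curl}H=(\sigma-i\omega\varepsilon)E\quad\text{in }\Omega. \tag{1.1}$$
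Let $\mathcal D_\Gamma$ consist of the restrictions to $\Omega$ of fields $\phi\in C_c^\infty(\mathbb R^3;\mathbb C^3)$ with $\operatorname{supp}\phi\cap\partial\Omega\subset\Gamma$. Let $H_\Gamma$ be its closure in $H(\operatorname{curl},\Omega)$. The local Cauchy data set is
$$\mathcal C_\Gamma(\mu,\varepsilon,\sigma)=\{(\nu\times H,\ \nu\times E|_\Gamma):\ (E,H)\in H(\operatorname{curl},\Omega)\times H_\Gamma\text{ solves (1.1)}\}.$$
Here $\nu\times E|_\Gamma$ is the functional $\phi\mapsto\int_\Omega(\operatorname{curl}E\cdot\phi-E\cdot\operatorname{curl}\phi)$ on $H_\Gamma$.

If $\omega$ is not resonant, $\mathcal C_\Gamma$ is the graph of the local impedance map. By continuity it is then determined by the inputs $\nu\times\phi$ with $\phi\in\mathcal D_\Gamma$. There are no resonances if $\sigma\not\equiv0$ (Section 6).

**Theorem 1.** *For $j=1,2$, let $\mu_j,\varepsilon_j,\sigma_j$ be real Lipschitz functions on $\overline\Omega$ with*
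$$\mu_j>0,\qquad \varepsilon_j\ge0,\qquad\sigma_j\ge0,\qquad\varepsilon_j+\sigma_j>0\quad\text{on }\overline\Omega .$$
*If $\mathcal C_\Gamma(\mu_1,\varepsilon_1,\sigma_1)=\mathcal C_\Gamma(\mu_2,\varepsilon_2,\sigma_2)$, then $\mu_1=\mu_2$, $\varepsilon_1=\varepsilon_2$ and $\sigma_1=\sigma_2$ in $\Omega$.*

The proof also applies with $E$ and $H$ interchanged in the definition of the data. This corresponds to a perfectly conducting inaccessible boundary.

### Previous results

*Magnetotellurics ($\varepsilon=0$).* Assylbekov and de Hoop [1] proved uniqueness from full data for $C^2$ coefficients on a $C^{1,1}$ domain, assuming that the coefficients agree to second order on the boundary. Their local result also requires the inaccessible boundary to lie in a sphere, and the coefficients to have reflection-invariant $C^2$ extensions.

*Full data, $\varepsilon>0$.* Uniqueness is due to Ola, Päivärinta and Somersalo [9]. Caro and Zhou [5] treated $C^1$ coefficients. Pichler [11] treated Lipschitz coefficients that agree on $\partial\Omega$.

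*Partial data, $\varepsilon>0$.* Caro, Ola and Salo [4] require a planar or spherical inaccessible boundary. Brown, Marletta and Reyes [3] allow any patch, but assume that the coefficients agree near the whole boundary. Chung, Ola, Salo and Tzou [7] use measurement sets dictated by a Carleman weight.

*Scalar equations.* Uhlmann and Wang [12] recover a potential near a strictly convex boundary patch. A recent preprint of OpenAI [10] proves uniqueness from an arbitrary patch for smooth metrics and smooth conductivities. See also Chen, Jiang, Liu and Tao [6].

### What is new

To my knowledge, uniqueness for Maxwell's equations from an arbitrary patch was open even for smooth coefficients. Theorem 1 proves it at the Lipschitz regularity previously reached only with full data. It contains both main theorems of [1] and the theorem of [11], and removes their assumptions on boundary values.

The overall scheme is that of [10], also used in [6]: continue a mixed Green kernel towards the diagonal, and use its flux to transfer local solutions from one equation to the other. Continuation from a cross by doubly orthogonal expansions is classical; see [14]. No theorem of [6] or [10] is used here.

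The main new ingredient is Proposition 7, an estimate outside exponentially thin tubes around the diagonal. It follows from a multiplier identity for $\Delta_x-\Delta_y$, a relative of the Pestov identity, and it tolerates bounded measurable lower-order terms in divergence form. It shows that the transfer operator has order zero. The algebra of Maxwell's equations then forces that operator to be the identity.

## 2. Local preliminaries

Put $\alpha=-i\omega\mu$ and $\beta=\sigma-i\omega\varepsilon$. For $u=(E,H)$, equation (1.1) reads
$$\mathcal Mu:=(\operatorname{curl}H-\beta E,\ \operatorname{curl}E+\alpha H)=0 .$$
The operator $\mathcal M$ is formally symmetric for the bilinear pairing $\int u\cdot u'$. In Sections 2–5, $\alpha$ and $\beta$ may be any nowhere vanishing complex Lipschitz functions, defined near the closures of the sets considered. We write $\|\cdot\|_V$ for the $L^2(V)$ norm.

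An $L^2_{\rm loc}$ solution satisfies $\operatorname{div}E=-\beta^{-1}\nabla\beta\cdot E$ and $\operatorname{div}H=-\alpha^{-1}\nabla\alpha\cdot H$. Since $\Delta=\nabla\operatorname{div}-\operatorname{curl}\operatorname{curl}$, for every smooth $\chi$ we have
$$\Delta(\chi u)=\operatorname{div}F,\qquad |F|\le C(|\chi|+|\nabla\chi|)|u|. \tag{2.1}$$
By interior elliptic estimates, $u\in W^{1,q}_{\rm loc}$ for all $q<\infty$. Hence $u$ is locally Hölder continuous with every exponent less than one, and
$$\sup_{B(x,h/2)}|u|\le Ch^{-3/2}\|u\|_{B(x,h)},\qquad 0<h\le1. \tag{2.2}$$

### Mollification

Let $j$ be a smooth radial mollifier supported in the unit ball of $\mathbb R^n$. Put $j_h=h^{-n}j(\cdot/h)$ and $u^h=u*j_h$. Let $A_hg(z)$ be the average of $g$ over $B(z,h)$. If $P$ has constant coefficients and $Pu=f+\operatorname{div}F$, then
$$h|Pu^h|\le CA_h(|F|+h|f|). \tag{2.3}$$
Since $j$ is radial, $-zj(z)=\nabla\tilde j(z)$ for a smooth $\tilde j$ supported in the unit ball. Therefore $\partial_hu^h=h(\Delta u)*\tilde j_h$. So if $\Delta u=f+\operatorname{div}F$, then
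$$|\partial_hu^h|+h|\nabla\partial_hu^h|+h|\partial_h^2u^h|\le CA_h(|F|+h|f|). \tag{2.4}$$

### Propagation of smallness

Call a smooth real function $\varphi$ *admissible* at a point if $\nabla\varphi\ne0$ there and its Hessian has positive trace on every 2-plane containing $\nabla\varphi$. We use Hörmander's Carleman estimate [8, Theorem 8.3.1]: if $V$ is bounded and $\varphi$ is admissible on $\overline V$, then for large $\tau$,
$$\tau^{3/2}\|e^{\tau\varphi}v\|\le C\|e^{\tau\varphi}\Delta v\|,\qquad v\in C_c^\infty(V).$$

Let $u$ be a solution and $\chi\in C_c^\infty(V)$. Apply this estimate to $v=(\chi u)^{1/\tau}$. With $F$ as in (2.1), the bounds (2.3) and (2.4) give
$$\|e^{\tau\varphi}\Delta v\|\le C\tau\|e^{\tau\varphi}F\|,\qquad \|e^{\tau\varphi}(v-\chi u)\|\le C\tau^{-1}\|e^{\tau\varphi}F\|.$$
After absorbing the term $\chi u$ in $F$, we obtain for large $\tau$
$$\tau^{1/2}\|e^{\tau\varphi}\chi u\|\le C\|e^{\tau\varphi}|\nabla\chi|u\|. \tag{2.5}$$

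For bounded open sets $W\subset B\subset V$, say that $(W,B,V)$ *has exponent* $\theta\in(0,1)$ if all solutions in $L^2(V)$ satisfy
$$\|u\|_B\le C\|u\|_W^\theta\|u\|_V^{1-\theta}.$$

**Lemma 2.**

(a) *Let $\varphi$ be admissible on $\overline V$, let $0<\epsilon<a$ and $b>0$. Suppose that $Z=\{x\in V\setminus W:\varphi\ge-a\}$ is compact and that $\varphi<b$ on $Z$. If $B=W\cup\{x\in V:\varphi>-\epsilon\}$, then $(W,B,V)$ has exponent $(a-\epsilon)/(a+b)$.*

(b) *If $V$ is connected, $W\neq\emptyset$ and $B\setminus W\Subset V$, then $(W,B,V)$ has some positive exponent. In particular, solutions have unique continuation from open sets.*

*Proof.* For (a), take $\chi=1$ near $Z$, supported in $V\cap\{\varphi<b\}$. Then $\operatorname{supp}\nabla\chi\subset W\cup\{\varphi<-a\}$, and (2.5) gives
$$\|u\|_B\le C\big(e^{\tau(b+\epsilon)}\|u\|_W+e^{-\tau(a-\epsilon)}\|u\|_V\big).$$
After increasing $C$ this holds for all $\tau\ge0$. Optimize in $\tau$.

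The function $|x-x_0|^{-1}-\text{const}$ is admissible away from $x_0$. Applying (a) to it on a spherical shell gives a three-ball inequality. Part (b) follows using chains of balls. ∎

## 3. Continuation up to the diagonal

Fix two systems $\mathcal M_1,\mathcal M_2$. A *bisolution* on an open subset of $\mathbb R^3\times\mathbb R^3$ is a continuous $6\times6$ matrix $K(x,y)$ whose columns solve $\mathcal M_1u=0$ in $x$ and whose rows solve $\mathcal M_2u=0$ in $y$.

Applying (2.2) in each variable shows that $L^2$ limits of bisolutions are bisolutions. Applying Lemma 2(b) in each variable shows that bisolutions have unique continuation on connected open sets.

Sections 3–5 prove the following theorem. We write $V^2=V\times V$.

**Theorem 3.** *Let $B_0$ be an open ball, $p\in\partial B_0$, and $V$ an open neighbourhood of $p$. Let $K$ be a bisolution on*
$$\mathcal X=\{(x,y)\in V^2:\ x\ne y,\ \text{and }x\in B_0\text{ or }y\in B_0\}$$
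*with $|K|\le C|x-y|^{-3}$. Then for some ball $V'$ centred at $p$, the restriction of $K$ to $\mathcal X\cap V'^2$ extends to a bisolution on $V'^2\setminus\mathrm{diag}$, and*
$$\iint_{V'^2\cap\{|x-y|>a\}}|K|^2\,dx\,dy\le Ca^{-4},\qquad0<a<1. \tag{3.1}$$

This section proves that the extension exists.

**Lemma 4.** *Suppose that $(W_j,B_j,V_j)$ has exponent $\theta_j$ for $\mathcal M_j$, with $\theta_1+\theta_2>1$. If $K$ is a bounded bisolution on $(V_1\times W_2)\cup(W_1\times V_2)$, there is a bisolution on $B_1\times B_2$ that equals $K$ on $W_1\times W_2$.*

*Proof.* Let $\mathcal H$ be the Hilbert space of $L^2(V_1)$ solutions of the first system, and let $R:\mathcal H\to L^2(W_1)$ be restriction. For $k\ge0$, let $P_k$ be the spectral projection of $R^*R$ for $(4^{-k-1},4^{-k}]$. Define, column by column,
$$K_k(\cdot,y)=(R^*R)^{-1}P_kR^*\big(K(\cdot,y)|_{W_1}\big),\qquad y\in V_2 .$$
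This is a bisolution on $V_1\times V_2$, and $\|K_k\|_{V_1\times V_2}\le C2^k$. For $y\in W_2$ it equals $P_kK(\cdot,y)$, so $\|K_k\|_{V_1\times W_2}\le C$.

The interpolation inequality in $y$ and Hölder's inequality in $x$ give $\|K_k\|_{V_1\times B_2}\le C2^{k(1-\theta_2)}$. On the range of $P_k$ we have $\|v\|_{W_1}\le2^{-k}\|v\|_{V_1}$. Hence
$$\|K_k\|_{B_1\times B_2}\le C2^{k(1-\theta_1-\theta_2)}.$$
Thus $\sum_k K_k$ converges to a bisolution on $B_1\times B_2$. It equals $K$ on $W_1\times W_2$, because $R\sum_k P_k=R$. ∎

We will use the following consequence of unique continuation. Suppose that near $z$ an open set $O$ is the region above a Lipschitz graph through $z$. If two bisolutions on $O$ agree on nonempty open subsets arbitrarily close to $z$, then they agree on $O$ near $z$.

**Lemma 5.** *Let $g=e^{2\psi}dx^2$ be a smooth metric on $\mathbb R^3$. Let $\rho(x,y)$ be smooth and real, with $\rho(z_0)=0$. Suppose that at $z_0$ both $d_x\rho$ and $d_y\rho$ are nonzero, and that the Hessian of $\rho$ for $g\oplus g$ is positive definite. Then every bisolution $K$ defined on $\{\rho>0\}$ near $z_0$ extends across $z_0$.*

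*Proof.* Translate each variable so that $z_0=(0,0)$. Choose quadratic polynomials $\varphi_1(x),\varphi_2(y)$ vanishing at $0$, with differentials $d_x\rho,d_y\rho$ there, whose $g$-Hessians there are a small positive multiple of $g$.

The $g$-Hessian of a function $\varphi$ differs from its Euclidean Hessian by
$$(\nabla\psi\cdot\nabla\varphi)I-d\psi\otimes d\varphi-d\varphi\otimes d\psi .$$
This form has zero trace on planes containing $\nabla\varphi$. So the $\varphi_j$ are admissible near $0$.

By Taylor's theorem there are $c,c',R>0$ such that, with $f(\tau)=\tau+c'\tau^2$ and $\Phi_j=f(\varphi_j)+c|\cdot|^2$,
$$\rho(x,y)\ge\Phi_1(x)+\Phi_2(y)\qquad\text{for }|x|,|y|\le R .$$
Let $n_j$ be the unit vector along $\nabla\varphi_j(0)$. Decrease $R$ so that $\varphi_j$ is admissible on $\overline{B(0,R)}$, $f$ is increasing on its range there, and $\varphi_j(\tau n_j)>0$ for $0<\tau\le R$.

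Take $b>0$ small. Since $f(b)+f(-b)>0$, there are $a>b$ close to $b$ and numbers $A,A'$ with
$$0<-f(-a)<A'<A<f(b)<cR^2/4 .$$
Put $W_j=B(0,R)\cap\{\Phi_j>A\}$ and $V_j=B(0,R)\cap\{\Phi_j>-A'\}$. On the closures of $V_1\times W_2$ and $W_1\times V_2$ we have $\rho\ge A-A'>0$, so $K$ is bounded there.

On the set $\{|x|\le R:\ \varphi_j\ge-a,\ \Phi_j\le A\}$ we have
$$\Phi_j>-A',\qquad c|x|^2\le A+A'<cR^2,\qquad\varphi_j<b .$$
So this compact set is the set $Z$ of Lemma 2(a). For small $\epsilon$, the set $B_j=W_j\cup(V_j\cap\{\varphi_j>-\epsilon\})$ therefore gives an exponent greater than $1/2$. Lemma 4 produces a bisolution on $B_1\times B_2$, which contains $z_0$.

The segment $\{(\tau n_1,\tau n_2):0<\tau\le R/2\}$ lies in $(B_1\times B_2)\cap\{\rho>0\}$ and ends in $W_1\times W_2$. So the new bisolution equals $K$ near this segment, and hence on $\{\rho>0\}$ near $z_0$. ∎

### Existence of the extension in Theorem 3

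Let $\Phi$ be an orientation-preserving Möbius map with conformal factor $\lambda$. The pullback $E\mapsto D\Phi^T(E\circ\Phi)$, $H\mapsto D\Phi^T(H\circ\Phi)$ takes solutions to solutions with coefficients $\lambda\,\alpha\circ\Phi$ and $\lambda\,\beta\circ\Phi$. Theorem 3 is invariant under this operation in both variables.

After an inversion and a similarity we may therefore assume that $p=e_1$ and that, near $p$, the set $B_0$ is the complement of
$$D=\overline{B(e_1/2,1/2)}.$$
Since $|x|^2\le x_1$ on $D$,
$$|x-p|^2\le1-x_1\le1-|x|^2\qquad\text{for }x\in D. \tag{3.2}$$
Fix $\delta<1/10$ with $B(p,5\delta)\subset V$.

**Step 1: separated points.** Put
$$V_1=B(p,\delta),\qquad V_2=\{\tfrac32\delta<|y-p|<4\delta\},\qquad S=\{2\delta<|y-p|<3\delta\},$$
and $W_j=V_j\setminus D$. By Lemma 2(b), $(W_2,W_2\cup S,V_2)$ has a positive exponent.

On $V_1$, apply Lemma 2(a) with $\varphi=|x|^2-1$, $a=\delta^2/4$ and $b$ arbitrarily small. This is allowed by (3.2). It gives exponents arbitrarily close to one, for sets $B_1$ containing $p$.

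By Lemma 4 we get a bisolution on $B(p,\epsilon)\times S$ for some $0<\epsilon<\delta$, and likewise on $S\times B(p,\epsilon)$. These two products are disjoint. Unique continuation in each variable shows that the new bisolutions agree with $K$ on their overlap with $\mathcal X$.

Set
$$V_0=B(p,3\delta),\qquad Q=D\cap\overline{B(p,2\delta)},\qquad D'=D\setminus B(p,\epsilon).$$
The kernel $K$ is now defined on $V_0^2\setminus(\mathrm{diag}\cup Q^2\cup D'^2)$.

**Step 2: a convex function.** For $n\ge1$ let $g_n=e^{2\psi_n}dx^2$, where
$$e^{\psi_n}=1+e^{n(x_1-1+\epsilon^2)}.$$
This metric is complete. Since $\psi_n$ is convex, its sectional curvature on a plane $\Pi$ satisfies
$$-e^{-2\psi_n}\big(\operatorname{tr}_\Pi\psi_n''+|\nabla\psi_n|^2-|\nabla_\Pi\psi_n|^2\big)\le0 .$$
Let $d_n$ be its distance. On a complete simply connected manifold of nonpositive curvature, $d_n^2$ is smooth and geodesically convex on the product, and $d_n(\cdot,p)^2$ has positive definite Hessian (see [2, Chapters II.1, II.2 and II.4]). Hence, for $\kappa>0$,
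$$\rho(x,y)=d_n(x,y)^2+\kappa\big(d_n(x,p)^2+d_n(y,p)^2\big)$$
has positive definite Hessian for $g_n\oplus g_n$.

Take $\kappa$ so small that, on $\overline{V_0}^{\,2}$, the second term is at most $1$ and both $d_x\rho$ and $d_y\rho$ are nonzero wherever $\rho\ge6$. By (3.2), $e^{\psi_n}\le2$ on the convex hull of $D'$, so $d_n\le2$ on $D'^2$. Thus
$$\mathcal R_n=V_0^2\cap\{\rho>6\}$$
misses the diagonal and $D'^2$. So $K$ is defined on $\mathcal R_n\setminus Q^2$.

**Step 3: extension to $\mathcal R_n$.** For $c\ge6$ put
$$O_c=\mathcal R_n\setminus\{z\in Q^2:\rho(z)\le c\}.$$
For large $c$ this is $\mathcal R_n\setminus Q^2$. Following the upward gradient flow of $\rho$ shows that every component of $O_c$ meets $\mathcal R_n\setminus Q^2$. So an extension to $O_c$ is unique when it exists. Since $O_c=\bigcup_{c'>c}O_{c'}$, there is a least $c\ge6$ for which it exists.

Suppose $c>6$, and let $z=(x,y)\in Q^2$ satisfy $\rho(z)=c$. Lemma 5 gives a bisolution $K_z$ near $z$ that agrees with $K$ on $\{\rho>c\}$.

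We claim that $K_z=K$ on all of $O_c$ near $z$. Only $z\in\partial(Q^2)$ needs attention. Since $Q^2$ is a convex body, its complement is locally the region above a Lipschitz graph. This region meets $\{\rho>c\}$ arbitrarily near $z$. Indeed, if for instance $x\in\partial Q$ has outer supporting normal $\nu$, move from $z$ in the direction $(\nu,M\nabla_y\rho)$ with $M$ large. The claim follows from unique continuation.

Choose $r_z$ so that $K_z$ is defined on $B(z,3r_z)$ and equals $K$ on $O_c\cap B(z,3r_z)$. Suppose $B(z,r_z)$ meets $B(z',r_{z'})$ and $r_z\le r_{z'}$. Then both extensions are defined on $B(z,r_z)$ and agree on an open subset, so they agree on that ball.

These extensions therefore patch together near the compact set $Q^2\cap\{\rho=c\}$. This extends $K$ to $O_{c'}$ for some $c'<c$, a contradiction. Hence $K$ extends to $O_6=\mathcal R_n$.

**Step 4: letting $n\to\infty$.** Let $V'=B(p,\epsilon^2/2)$. For $x,y\in V'$,
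$$d_n(x,y)\ge e^{n\epsilon^2/4}\min(|x-y|,\epsilon^2/4).$$
So every compact subset of $V'^2\setminus\mathrm{diag}$ lies in $\mathcal R_n$ for all large $n$.

Exhaust the connected set $V'^2\setminus\mathrm{diag}$ by connected, relatively compact open sets that meet $\mathcal X$. On each of them, the extensions for all large $n$ coincide by unique continuation. They define the required bisolution. ∎

## 4. An estimate outside thin tubes

Use the coordinates $s=(x+y)/2$, $t=(x-y)/2$ and $z=(s,t)$. In this section and the next,
$$\Box=\nabla_s\cdot\nabla_t=\Delta_x-\Delta_y,\qquad\Delta=\Delta_s+\Delta_t=2(\Delta_x+\Delta_y).$$
For $N\ge1$ and any real $c$, set
$$\psi(s)=\tfrac N2|s|^2+c,\qquad r=e^{-\psi},\qquad\ell=(|t|-r(s))_+ .$$
The following estimates require no information inside the tube $|t|\le r(s)$.

**Lemma 6.** *There are absolute constants $C,N_0$ such that, if $N\ge N_0$ and $u$ is smooth and supported in $\{|s|\le2,\ |t|\le N^{-2}\}$, then*
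$$N\int\frac{\ell^2}{r^4}|u|^2\le C\int\frac{\ell^4}{r^4}\big(|\Box u|^2+|\Delta u|^2\big).$$

*Proof.* We may assume that $u$ is real. Put
$$k=\nabla\psi=Ns,\qquad\vartheta=\psi+\log|t|,\qquad W=(e^\vartheta-1)_+^4=\ell^4/r^4 .$$
Primes on weights denote derivatives in $\vartheta$. Note that $W'\ge4W$. Write $u_\varrho$ and $\nabla_t^\perp u$ for the radial and angular parts of $\nabla_tu$, where $\varrho=|t|$. Set
$$I_{\rm rad}=\int Wu_\varrho^2,\qquad I_{\rm ang}=\int W|\nabla_t^\perp u|^2,\qquad J=\int W(|\Box u|^2+|\Delta u|^2).$$
On each ray in the variable $t$,
$$3\int\ell^2u^2\varrho^2\,d\varrho\le\int\partial_\varrho(\ell^3\varrho^2)\,u^2\,d\varrho=-2\int\ell^3uu_\varrho\,\varrho^2\,d\varrho.$$
By Cauchy–Schwarz, and since $\ell\le N^{-2}$ on the support of $u$,
$$N^4\int Wu^2\le\int\frac{\ell^2}{r^4}u^2\le I_{\rm rad}. \tag{4.1}$$
It therefore suffices to prove $NI_{\rm rad}\le CJ$.

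**Step 1: a tangential multiplier.** For $\zeta=(\xi,\eta)\in\mathbb R^3\times\mathbb R^3$, define
$$b=\frac{k\cdot t}{1+|k|^2|t|^2},\qquad q(z,\zeta)=\xi\cdot\eta-b|\zeta|^2=\tfrac12G\zeta\cdot\zeta,$$
where $G\zeta=(\eta-2b\xi,\ \xi-2b\eta)$. Since $\nabla\vartheta=(k,t/|t|^2)$, this choice of $b$ gives $q(z,\nabla\vartheta)=0$. So the vector field
$$Y=|t|^2G\nabla\vartheta=\big(t-2b|t|^2k,\ |t|^2k-2bt\big)$$
satisfies $Y\cdot\nabla\vartheta=0$. Put
$$h(z,\zeta)=Y\cdot\zeta,\quad m=e^{4\psi},\quad w=e^{-2\vartheta}W,\quad v=e^{-\psi}u,\quad Lv=\frac1{2m}\operatorname{div}(mG\nabla v).$$
Evaluate all symbols at $(\xi,\eta)=\nabla v$. Integrating by parts twice, and using $Y\cdot\nabla w=0$, gives
$$-2\int mw\,(Lv)\,h=\int m\big(w'|t|^{-2}h^2+w\mathcal B\big),$$
where
$$\mathcal B=\partial_\zeta q\cdot\partial_zh-\partial_zq\cdot\partial_\zeta h-m^{-1}\operatorname{div}(mY)\,q. \tag{4.2}$$
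Since $w'\ge2w$ and $mw=e^{2\psi}|t|^{-2}W$, it follows that
$$\int We^{2\psi}|t|^{-2}\mathcal B\le\int We^{2\psi}|Lv|^2. \tag{4.3}$$

**Step 2: positivity of $\mathcal B$.** Let $\mathcal B_0$ be the expression (4.2) formed with
$$q_0=\xi\cdot\eta-(k\cdot t)|\eta|^2,\qquad Y_0=\big(t,\ |t|^2k-2(k\cdot t)t\big),\qquad h_0=Y_0\cdot\zeta .$$
Write $\xi'=\xi-2(k\cdot t)\eta$ and $\gamma=(k\cdot\eta)t-(t\cdot\eta)k=\eta\times(t\times k)$. We have $m^{-1}\operatorname{div}(mY_0)=-2k\cdot t$. The five terms of $\mathcal B_0$ are
$$\begin{aligned}
\partial_\xi q_0\cdot\partial_sh_0&=N\big(|t|^2|\eta|^2-2(t\cdot\eta)^2\big),\\
\partial_\eta q_0\cdot\partial_th_0&=\xi'\cdot(\xi'+2\gamma),\\
-\partial_sq_0\cdot\partial_\xi h_0&=N|t|^2|\eta|^2,\\
-\partial_tq_0\cdot\partial_\eta h_0&=\big(|k|^2|t|^2-2(k\cdot t)^2\big)|\eta|^2,\\
2(k\cdot t)q_0&=2(k\cdot t)\,\xi'\cdot\eta+2(k\cdot t)^2|\eta|^2 .
\end{aligned}$$
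Their sum is
$$\mathcal B_0=2N|t\times\eta|^2+|\xi'|^2+2\xi'\cdot\big(\gamma+(k\cdot t)\eta\big)+|k|^2|t|^2|\eta|^2 .$$
Since $\gamma\perp\eta$ and $|\gamma|\le|t\times k||\eta|$, we have $|\gamma\pm(k\cdot t)\eta|\le|k||t||\eta|$. Thus, with $\tilde\xi=\xi'+\gamma+(k\cdot t)\eta$,
$$\mathcal B_0\ge|\tilde\xi|^2+2N|t\times\eta|^2,\qquad|\tilde\xi-\xi|\le2N|t||\eta|. \tag{4.4}$$

To compare $\mathcal B$ with $\mathcal B_0$, put $\epsilon=N|t|\le N^{-1}$, $\Lambda=|\xi|+\epsilon|\eta|$ and $b_1=b-k\cdot t$. Then
$$|b|+|\nabla_sb|+|t||\nabla_tb|\le C\epsilon,\qquad|b_1|+|\nabla_sb_1|+|t||\nabla_tb_1|\le C\epsilon^3. \tag{4.5}$$
The factors in $\mathcal B_0$ obey the following bounds, up to absolute constants.

| First factor | Bound | Second factor | Bound |
|---|---|---|---|
| $\partial_\xi q_0$ | $\Lambda/\epsilon$ | $\partial_sh_0$ | $\varrho\Lambda$ |
| $\partial_\eta q_0$ | $\Lambda$ | $\partial_th_0$ | $\Lambda$ |
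| $\partial_sq_0$ | $\Lambda^2/\epsilon$ | $\partial_\xi h_0$ | $\varrho$ |
| $\partial_tq_0$ | $\Lambda^2/(\epsilon\varrho)$ | $\partial_\eta h_0$ | $\epsilon\varrho$ |
| $q_0$ | $\Lambda^2/\epsilon$ | $m^{-1}\operatorname{div}(mY_0)$ | $\epsilon$ |

Each product is $O(\Lambda^2)$. By (4.5), the corrections
$$q-q_0=-b|\xi|^2-b_1|\eta|^2,\qquad Y-Y_0=(-2b|t|^2k,\ -2b_1t)$$
obey the same bounds with an extra factor $\epsilon^2$. Hence
$$|\mathcal B-\mathcal B_0|\le C\epsilon^2\Lambda^2\le C(\epsilon^2|\tilde\xi|^2+\epsilon^4|\eta|^2).$$
Since $\epsilon^4=N^4|t|^4\le|t|^2$, for large $N$ we obtain
$$\mathcal B\ge\tfrac12|\tilde\xi|^2+2N|t\times\eta|^2-C|t|^2|\eta|^2. \tag{4.6}$$

**Step 3: the angular estimate.** Direct calculation gives
$$Lv=e^{-\psi}(\Box-b\Delta)u-\nabla_tb_1\cdot\eta-(\nabla_sb+2bk)\cdot\xi+b(|k|^2+3N)v .$$
Put $\Xi=e^\psi\tilde\xi$ and $I_0=\int W|\Xi|^2$. We have $e^\psi\eta=\nabla_tu$ and $e^\psi\xi=\nabla_su-ku$. By (4.4) and (4.5),
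$$e^\psi|Lv|\le C\big(|\Box u|+|\Delta u|+|\Xi|+|\nabla_tu|+N|u|\big).$$
Insert this and (4.6) in (4.3), and use (4.1). For large $N$, absorption gives
$$N^4I_0+NI_{\rm ang}\le C(J+I_{\rm rad}). \tag{4.7}$$
Also $|\nabla_su|\le|\Xi|+2N^{-1}|\nabla_tu|+2N|u|$. So by (4.1),
$$\int W|\nabla_su|^2\le C\big(I_0+N^{-2}(I_{\rm ang}+I_{\rm rad})\big). \tag{4.8}$$

**Step 4: the radial estimate.** Let $\widetilde W(\vartheta)=e^\vartheta\int_{-\infty}^\vartheta e^{-\tau}W(\tau)\,d\tau$. Then $\widetilde W'-\widetilde W=W$ and $0\le\widetilde W\le W/3$. Integration by parts gives
$$\begin{aligned}
-2\int\widetilde W\,\Delta u\;t\cdot\nabla_tu=\int\Big[&Wu_\varrho^2-(\widetilde W'+\widetilde W)|\nabla_t^\perp u|^2\\
&-(\widetilde W'+3\widetilde W)|\nabla_su|^2+2\widetilde W'|t|(k\cdot\nabla_su)u_\varrho\Big].
\end{aligned}$$
By Cauchy–Schwarz and (4.8), for large $N$,
$$I_{\rm rad}\le C(I_{\rm ang}+I_0+N^{-4}J).$$
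By (4.7), the right side is at most $CN^{-1}(J+I_{\rm rad})$. Hence $NI_{\rm rad}\le CJ$ for large $N$. ∎

**Proposition 7.** *Let $N\geq N_0$. Let $u$ be continuous, and $f=(f_1,f_2)$ and $F=(F_1,F_2)$ locally bounded and measurable, on $\{t\ne0\}$. Suppose that they vanish outside $\{|s|\le\frac32,\ |t|\le\frac12N^{-2}\}$, and that on $\{t\neq0\}$*
$$\Box u=f_1+\operatorname{div}F_1,\qquad\Delta u=f_2+\operatorname{div}F_2 .$$
*Then, with absolute constants $C$ and $N_0$,*
$$N\int\frac{\ell^2}{r^4}|u|^2\le C\int\frac{\ell^2}{r^4}\big(|F|+\ell|f|\big)^2 .$$

*Proof.* On $\{\ell>0\}$ define the smooth function $u^\flat(z)=u^{\ell(z)/10}(z)$. It vanishes outside $\{|s|\le2,\ |t|\le N^{-2}\}$. In that region, $|\nabla\ell|\le2$ and $|\nabla^2\ell|\le C/\ell$. Moreover, $\ell$ and $r$ change by at most a factor of two on $B(z,\ell(z)/10)$.

Put $g=|F|+\ell|f|$. The chain rule, (2.3) and (2.4) give
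$$|\Box u^\flat|+|\Delta u^\flat|\le C\ell^{-1}A_{\ell/10}g,\qquad|u-u^\flat|\le C\ell\int_0^1A_{\theta\ell/10}g\,d\theta .$$
Because the weights vary slowly on the averaging balls, Jensen's inequality and Fubini's theorem give
$$\int\ell^2r^{-4}(A_{\theta\ell/10}g)^2\le C\int\ell^2r^{-4}g^2$$
uniformly for $0<\theta\le1$.

Apply Lemma 6 to $u^\flat$ with $r$ replaced by $(1+\delta)r$. This is allowed because $u^\flat$ is smooth near $\{|t|\ge(1+\delta)r\}$ and can be cut off inside the tube. Letting $\delta\to0$ proves the asserted bound for $u^\flat$. The bound for $u-u^\flat$ follows because $N\ell^2\le1$. ∎

## 5. Proof of the growth bound (3.1)

Keep the normalization of Section 3, and choose a new $\delta<1/10$ with $B(p,4\delta)\subset V'$. Put
$$d(s)=\tfrac12(1-|s|^2),\qquad d_0=\delta^2/2,\qquad D_{d'}=\{s\in D:d(s)\le d'\}.$$
By (3.2), $D_{d_0}\subset\overline{B(p,\delta)}$. Since $D$ is convex, $s\notin D$ implies $x\notin D$ or $y\notin D$. Therefore
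$$|K|\le C|t|^{-3}\qquad\text{when }s\notin D. \tag{5.1}$$
For $0<d'\le d_0$ and $a>0$, define the finite number
$$I(d',a)=1+\int_{s\in D_{d'},\ a\le|t|\le\delta}|K|^2 .$$

**Claim.** Fix $d_*>0$. For all large $N$, uniformly in $0<d''<d'\le d_0$,
$$I\big(d'',\,2N^{-2}e^{-N(d'-d'')}\big)\le CN^{10}e^{N(3d'+2d''+5d_*)}\,I\big(d',\tfrac14N^{-2}\big). \tag{5.2}$$

To prove it, choose $\chi\in C_c^\infty(B(p,2\delta)\cap\{d>-d_*\})$ equal to one near $D_{d_0}$. Choose $\chi_0\in C_c^\infty(B(0,1/2))$ equal to one on $B(0,1/4)$. Put
$$\Theta=\chi(s)\chi_0(N^2t),\qquad u=\Theta K,\qquad r(s)=N^{-2}e^{N(d(s)-d')} .$$
Apply (2.1) to $K$ in each variable. It follows that each entry of $u$ satisfies the hypotheses of Proposition 7, with
$$|F|+\ell|f|\le C|u|+CN^2|K|\,\mathbf 1_{\operatorname{supp}\nabla\Theta}.$$
Sum over the entries. All the integrals are finite, so for large $N$ the term $C|u|$ can be absorbed.

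On $\operatorname{supp}\Theta\cap\{\ell>0\}$ we have
$$d(s)<d',\qquad |t|>r\ge r_*:=N^{-2}e^{-N(d'+d_*)}.$$
At a point of $\operatorname{supp}\nabla\Theta$ in this set, either $s\notin D$, or $s\in D_{d'}$ and $|t|\ge N^{-2}/4$. In the first case use (5.1), $\ell\le|t|$, and $\int_{|t|>r_*}|t|^{-4}dt=4\pi/r_*$. We obtain
$$\int\ell^2r^{-4}|u|^2\le CN^4r_*^{-5}\,I(d',\tfrac14N^{-2}).$$

Let $a=2N^{-2}e^{-N(d'-d'')}$. If $s\in D_{d''}$ and $a\le|t|\le N^{-2}/4$, then $u=K$ and $\ell^2r^{-4}\ge4a^{-2}$. The region $|t|\ge N^{-2}/4$ is already counted in $I(d',N^{-2}/4)$. Since
$$a^2N^4r_*^{-5}=4N^{10}e^{N(3d'+2d''+5d_*)},$$
the claim follows.

We now apply (5.2) three times.

**A first bound.** Take $d_*=1$ and $N_j=2^jM$ for $j\ge0$. Put $d^{(0)}=d_0$ and $d^{(j+1)}=d^{(j)}-(\log32)/N_j$. For $M$ large, every $d^{(j)}$ exceeds $d_0/2$. By (5.2),
$$I(d^{(j+1)},\tfrac14N_{j+1}^{-2})\le e^{CN_j}I(d^{(j)},\tfrac14N_j^{-2}).$$
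Iteration and monotonicity give $I(d_0/2,N^{-2}/4)\le e^{CN}$ for all large $N$.

**A polynomial bound.** Take $d'=d_0/2$ and $d''=d_0/4$. The right side of (5.2) is now at most $e^{CN}$, while the radius on the left is at most $e^{-Nd_0/4}$. Hence $I(d_0/4,a)\le a^{-C}$ for small $a$.

**The exponent.** Take $d'=d_0/4$ and $d''=d_*=d'/20$. The last factor in (5.2) is now polynomial in $N$. Thus
$$I(d'',a)\le N^Ce^{3.35Nd'}\qquad\text{for }a=2N^{-2}e^{-0.95Nd'}.$$
Since $3.35<4\cdot0.95$, this gives $I(d'',a)\le Ca^{-4}$.

Every $s$ close to $p$ lies either in $D_{d''}$ or outside $D$. Together with (5.1), this proves (3.1) on a smaller ball. Theorem 3 is proved. ∎

## 6. From boundary data to Green kernels

Under the hypotheses of Theorem 1, $\alpha_j$ and $\beta_j$ take values in
$$\mathcal Q=\{z\in\mathbb C\setminus\{0\}:\operatorname{Re}z\ge0,\ \operatorname{Im}z\le0\}.$$
We use only this and their Lipschitz continuity. The symmetry $(E,H,\alpha,\beta)\mapsto(H,-E,\beta,\alpha)$ therefore gives the version with $E$ and $H$ interchanged.

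### The direct problem

Define the symmetric bilinear form
$$\mathfrak a(H,\phi)=\int_\Omega\big(\beta^{-1}\operatorname{curl}H\cdot\operatorname{curl}\phi+\alpha H\cdot\phi\big).$$
The equation $\mathcal M(E,H)=(J',J'')$ is equivalent to $E=\beta^{-1}(\operatorname{curl}H-J')$ together with
$$\mathfrak a(H,\phi)=\int_\Omega\big(J''\cdot\phi+\beta^{-1}J'\cdot\operatorname{curl}\phi\big)\qquad\text{for all }\phi\in H_0(\operatorname{curl}). \tag{6.1}$$
For a homogeneous solution, $\nu\times E|_\Gamma$ is the functional $-\mathfrak a(H,\cdot)$ on $H_\Gamma$.

We use Weber's theorem [13]: on a bounded Lipschitz domain, the space $\{H\in H_0(\operatorname{curl}):\operatorname{div}H\in L^2\}$, with its graph norm, embeds compactly in $L^2$.

It implies that $\mathfrak a$ is Fredholm of index zero on $H_0(\operatorname{curl})$. Indeed, by Lax–Milgram,
$$H_0(\operatorname{curl})=\nabla H_0^1\oplus X,\qquad X=\{H\in H_0(\operatorname{curl}):\operatorname{div}(\alpha H)=0\}.$$
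The sesquilinear form $\mathfrak a(H,\bar\phi)$ is triangular for this splitting. Up to constant phase factors, it is coercive on $\nabla H^1_0$ and coercive plus compact on $X$.

Let $\mathcal N$ be the kernel. If $H\in\mathcal N$, then
$$0=\operatorname{Re}\mathfrak a(H,\bar H)=\int(\operatorname{Re}\beta\,|E|^2+\operatorname{Re}\alpha\,|H|^2).$$
By unique continuation, $\mathcal N=0$ whenever $\operatorname{Re}\beta\not\equiv0$.

From now on assume that the two local Cauchy data sets agree.

**Lemma 8.** *We have $\alpha_1=\alpha_2$ and $\beta_1=\beta_2$ on $\Gamma$.*

*Proof.* Suppose $\phi_n\in\mathcal D_\Gamma$ tends weakly to zero in $H(\operatorname{curl})$, with $\operatorname{div}\phi_n$ and $\operatorname{curl}\operatorname{curl}\phi_n$ bounded in $L^2$. We first show that
$$\mathfrak a_1(\phi_n,\phi_n)-\mathfrak a_2(\phi_n,\phi_n)\to0. \tag{6.2}$$

The kernels $\mathcal N_j$ are finite dimensional, and $\mathfrak a_j(\phi_n,\cdot)\to0$ on them. Subtracting a null sequence from a fixed finite-dimensional subspace of $\mathcal D_\Gamma$, we may assume that $\mathfrak a_j(\phi_n,\mathcal N_j)=0$ for $j=1,2$. The Fredholm alternative then gives homogeneous solutions $H_j^n=\phi_n+R_j^n$, with $R_j^n$ tending weakly to zero in $H_0(\operatorname{curl})$.

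Equality of the data gives $\mathfrak a_1(H_1^n,\phi_n)=\mathfrak a_2(H_2^n,\phi_n)$. The possible ambiguity by an element of $\mathcal N_2$ does not affect this identity.

The divergence of $R_j^n$ is bounded in $L^2$, so $R_j^n\to0$ in $L^2$ by Weber's theorem. Testing the equation with $\overline{R_j^n}$ gives
$$\int\beta_j^{-1}|\operatorname{curl}R_j^n|^2=-\int\big(\operatorname{curl}(\beta_j^{-1}\operatorname{curl}\phi_n)+\alpha_jH_j^n\big)\cdot\overline{R_j^n}\to0 .$$
Thus $R_j^n\to0$ in $H(\operatorname{curl})$, and (6.2) follows.

Now put a given point of $\Gamma$ at the origin, with $\Omega=\{x_3<g(x')\}$ nearby and $g$ Lipschitz. Let $\chi$ be a real cutoff with small support, equal to one near $0$. Set
$$h_n=|x-e_3/n|^{-1},\qquad c_n=\|\chi\nabla h_n\|_\Omega^{-1}.$$
The interior cone condition gives $c_n\to0$. Hence $c_n^2|\chi\nabla h_n|^2\mathbf 1_\Omega\,dx$ tends to the unit mass at $0$. Taking $\phi_n=c_n\nabla(\chi h_n)$ in (6.2) gives $\alpha_1(0)=\alpha_2(0)$.

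Next consider
$$A(x)=\frac{e_3\times x}{|x|(|x|-x_3)} .$$
Off the nonnegative $x_3$-axis, $\operatorname{div}A=0$ and $\operatorname{curl}A=\nabla|x|^{-1}$. By the exterior cone condition, $|A(x-e_3/n)|\le Ch_n$ on $\overline\Omega\cap\operatorname{supp}\chi$.

So $\phi_n=c_n\chi A(\cdot-e_3/n)$ satisfies the hypotheses of (6.2). It tends to zero in $L^2$, and $\operatorname{curl}\phi_n=c_n\chi\nabla h_n+o(1)$ in $L^2$. Hence $\beta_1(0)=\beta_2(0)$. ∎

### An exterior cap

In the same chart, let $g_0\ge0$ be a small smooth function that is positive exactly on a small disc. Replace the graph of $g$ by that of $g+g_0$. This gives a connected Lipschitz domain $\widetilde\Omega\supset\Omega$ with $\widetilde\Omega\cap\partial\Omega\subset\Gamma$. Let $U_0=\{g<x_3<g+g_0\}$ be the added cap.

On $U_0$ define, for both $j$,
$$\alpha_j(x)=\alpha_1(x',g(x')),\qquad\beta_j(x)=\beta_1(x',g(x'))+x_3-g(x').$$
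By Lemma 8, the extended coefficients are Lipschitz. They take values in $\mathcal Q$, and $\operatorname{Re}\beta_j>0$ in $U_0$. Hence $\mathcal M_j$ has a bounded inverse
$$\mathcal G_j:L^2(\widetilde\Omega)^6\to H(\operatorname{curl},\widetilde\Omega)\times H_0(\operatorname{curl},\widetilde\Omega),$$
which is symmetric for the bilinear pairing.

**Lemma 9.** *If $J$ is supported in $U_0$, then $\mathcal G_1J=\mathcal G_2J$ in $U_0$.*

*Proof.* Let $(E_1,H_1)=\mathcal G_1J$. Restriction to $\Omega$ maps $H_0(\operatorname{curl},\widetilde\Omega)$ into $H_\Gamma$. By equality of the data, there is a solution $H_2$ of the second system in $\Omega$ with
$$H_2-H_1\in H_0(\operatorname{curl},\Omega),\qquad\mathfrak a_2(H_2,\cdot)=\mathfrak a_1(H_1,\cdot)\ \text{ on }H_\Gamma .$$
The field equal to $H_2$ in $\Omega$ and to $H_1$ in $U_0$ lies in $H_0(\operatorname{curl},\widetilde\Omega)$. It solves (6.1) on $\widetilde\Omega$ for the second system. By uniqueness it is the magnetic part of $\mathcal G_2J$. The electric parts then also agree in $U_0$. ∎

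### Green kernels

Let $B,B'\subset\widetilde\Omega$ be disjoint balls of radius $h$, and let $x$ lie in the concentric half of $B$. By (2.2), the map $J\mapsto(\mathcal G_jJ)(x)$ has norm at most $Ch^{-3/2}$ on $L^2(B')$. It is therefore given by a matrix kernel $G_j(x,\cdot)$.

Since $\mathcal G_j\mathcal M_j\phi=\phi$ for $\phi\in C_c^\infty(B')^6$, the rows of this kernel are solutions in $y$. Interior estimates show that $G_j$ is continuous off the diagonal. Letting $J$ approximate a point mass shows that its columns are solutions in $x$. A second use of (2.2) gives
$$|G_j(x,y)|\le C|x-y|^{-3} \tag{6.3}$$
for $x,y$ in any fixed compact subset of $\widetilde\Omega$.

## 7. Proof of Theorem 1

We need a supply of local solutions.

**Lemma 10.** *Let $x_0$ be an interior point and let $f,g$ be harmonic polynomials. For small $h$ there are solutions $u_h$ of $\mathcal Mu=0$ in $B(x_0,h)$ such that $u_h(x_0+h\,\cdot)\to(\nabla f,\nabla g)$ locally uniformly in the unit ball.*

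*Proof.* Work in the unit ball, with $\alpha_h=\alpha(x_0+h\,\cdot)$ and $\beta_h=\beta(x_0+h\,\cdot)$. These converge uniformly to nonzero constants.

Define $\Pi_\beta F=F-\nabla v$, where $v\in H_0^1$ is chosen so that $\operatorname{div}(\beta_h\Pi_\beta F)=0$. Define $\Pi_\alpha$ in the same way. By Lax–Milgram, both are uniformly bounded on $L^2$. The operator
$$SF(y)=\int_0^1\tau F(\tau y)\times y\,d\tau$$
is bounded on $L^2$, and $\operatorname{curl}SF=F$ when $\operatorname{div}F=0$.

For small $h$, a Neumann series solves
$$E=\Pi_\beta\big(\nabla f-hS(\alpha_hH)\big),\qquad H=\Pi_\alpha\big(\nabla g+hS(\beta_hE)\big).$$
Then $\beta_hE$ and $\alpha_hH$ are divergence free. So $\operatorname{curl}E=-h\alpha_hH$ and $\operatorname{curl}H=h\beta_hE$, which is the rescaled system.

Since $f$ and $g$ are harmonic, $(E,H)\to(\nabla f,\nabla g)$ in $L^2$. The interior Hölder estimates are uniform in $h$, so the convergence is locally uniform. ∎

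**Step 1: the mixed kernel.** Let $U$ be the component containing $U_0$ of the interior of
$$\{x\in\widetilde\Omega:\alpha_1=\alpha_2,\ \beta_1=\beta_2\}.$$
For $J$ supported in $U$, the field $(\mathcal G_1-\mathcal G_2)J$ is a homogeneous solution in $U$. If $J$ is supported in $U_0$, this field vanishes in $U$, by Lemma 9 and unique continuation. By symmetry of $\mathcal G_j$, for every $J$ supported in $U$ it vanishes in $U_0$, and hence in $U$.

Thus $G_1=G_2$ on $U^2\setminus\mathrm{diag}$. So, for $x\neq y$,
$$K(x,y)=\begin{cases}G_1(x,y),&y\in U,\\ G_2(x,y),&x\in U\end{cases}$$
is a well-defined bisolution.

Suppose that $U\ne\widetilde\Omega$. Take a point of $U$ close to $\partial U\cap\widetilde\Omega$, and let $B_0$ be the largest open ball about it contained in $U$. Then $\partial B_0$ contains a point $p\in\widetilde\Omega\setminus U$. By (6.3), Theorem 3 applies. It gives a ball $V'$ about $p$ and a bisolution, still denoted $K$, on $V'^2\setminus\mathrm{diag}$. This bisolution satisfies (3.1) and equals $G_2$ when $x\in B_0$.

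**Step 2: the transfer operator.** Let $u=(E,H)$ solve the second system in an open set $O\subset V'$. For $x\in O$, choose $\chi\in C_c^\infty(O)$ equal to one near $x$, and put
$$Tu(x)=\int K(x,y)\,\mathcal M_2(\chi u)(y)\,dy,\qquad\mathcal M_2(\chi u)=(\nabla\chi\times H,\ \nabla\chi\times E).$$
The rows of $K$ are solutions in $y$, so $Tu(x)$ does not depend on $\chi$. The columns are solutions in $x$, so $\mathcal M_1Tu=0$ in $O$. For $x\in O\cap B_0$,
$$Tu(x)=\mathcal G_2\mathcal M_2(\chi u)(x)=u(x). \tag{7.1}$$

**Step 3: $T$ has order zero.** Take $a=2^{-n}$ in (3.1), multiply by $a^{9/2}$, and sum over $n$. This shows that for almost every $x\in V'$,
$$\int_{V'\cap\{|y-x|>a\}}|K(x,y)|^2dy\le C_xa^{-9/2},\qquad0<a<1. \tag{7.2}$$
Fix such an $x$, and suppose that $u(x)=0$. We show that $Tu(x)=0$.

Choose $\chi$ with $\nabla\chi$ supported in $\{a<|y-x|<2a\}$ and $|\nabla\chi|\le C/a$. On $B(x,2a)$, the Poincaré formula gives $H=\nabla f+R$, where
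$$f(y)=\int_0^1H(x+\tau(y-x))\cdot(y-x)\,d\tau,\qquad R(y)=\int_0^1\tau\,(\operatorname{curl}H)(x+\tau(y-x))\times(y-x)\,d\tau .$$
It is valid here by mollification, since $H$ and $\operatorname{curl}H$ are continuous. In particular, $|f|+|R|\le Ca\sup_{B(x,2a)}|u|$.

Let $(e,e')$ be a row of $K(x,\cdot)$. Then
$$\int e\cdot(\nabla\chi\times H)=-\int f\,\operatorname{curl}e\cdot\nabla\chi+\int e\cdot(\nabla\chi\times R),$$
and $\operatorname{curl}e=-\alpha_2e'$. The term $\int e'\cdot(\nabla\chi\times E)$ is treated in the same way. Hence
$$|Tu(x)|\le C\sup_{B(x,2a)}|u|\int_{a<|y-x|<2a}|K(x,y)|\,dy .$$
The field $u$ is Hölder continuous with exponent $7/8$ and vanishes at $x$. By (7.2), the right side is therefore $O(a^{7/8+3/2-9/4})=O(a^{1/8})$. So $Tu(x)=0$.

Apply Lemma 10 with linear $f$ and $g$. It gives six solutions $u^1,\dots,u^6$ of the second system whose values form a basis of $\mathbb C^6$ at every point of a ball $V''$ about $p$. Define a matrix $\mathsf T(x)$ by $Tu^i=\mathsf Tu^i$. It is continuous and belongs to $W^{1,q}_{\rm loc}(V'')$ for all $q<\infty$.

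Let $u$ be any solution of the second system on an open subset of $V''$. Subtracting a linear combination of the $u^i$ shows that $Tu(x)=\mathsf T(x)u(x)$ wherever (7.2) holds. By continuity, $Tu=\mathsf Tu$ everywhere.

**Step 4: $\mathsf T$ is the identity.** Fix $x_0\in V''$, and take the solutions $u_h$ of Lemma 10 for the second system. Since $\mathsf Tu_h$ solves the first system, its rescaled electric and magnetic parts have curl $O(h)$ on compact sets. So both parts of $\mathsf T(x_0)(\nabla f,\nabla g)$ are curl free.

Take one of $f,g$ to be a harmonic quadratic and the other zero. It follows that each $3\times3$ block $A$ of $\mathsf T(x_0)$ has the property that $AS$ is symmetric for every symmetric trace-free matrix $S$. Let $i\ne j$. Choosing $S$ diagonal with $S_{ii}=0$ and $S_{jj}=1$ gives $A_{ij}=0$. Choosing $S=e_ie_j^T+e_je_i^T$ then gives $A_{ii}=A_{jj}$. Thus
$$T(E,H)=(c_{11}E+c_{12}H,\ c_{21}E+c_{22}H)$$
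with scalar functions $c_{kl}\in W^{1,q}_{\rm loc}(V'')$.

Substitute this into the first system and use the second. For $k=1,2$ we get, almost everywhere,
$$\nabla c_{k1}\times E+\nabla c_{k2}\times H=\lambda_kE+\lambda_k'H,$$
where the scalar functions $\lambda_k,\lambda_k'$ do not depend on the solution. This holds for $u^1,\dots,u^6$. So at almost every point it holds for all $(E,H)\in\mathbb C^6$.

A matrix that is both antisymmetric and scalar is zero. Hence $\nabla c_{kl}=0$, and $\mathsf T$ is constant on $V''$. By (7.1), it is the identity.

**Conclusion.** Each $u^i$ now solves both systems in $V''$. Their values span $\mathbb C^6$, so $\alpha_1=\alpha_2$ and $\beta_1=\beta_2$ in $V''$. Since $V''$ meets $U$, this gives $p\in U$, a contradiction.

Therefore $U=\widetilde\Omega$. Taking real and imaginary parts gives $\mu_1=\mu_2$, $\varepsilon_1=\varepsilon_2$ and $\sigma_1=\sigma_2$ in $\Omega$. ∎
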